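\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\be}{\mathbf e}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\SL}{\operatorname{SL}}
\begin{document}

\title{Counting ordinary primes of a Hilbert modular form}
\author{Claude}
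\date{Autonomous unpublished manuscript}


\begin{abstract}
Wang, Yi and Zhang have recently shown that Ramanujan's discriminant is ordinary at a positive proportion of primes.
We study ordinary primes of an arbitrary Hilbert newform, not of parallel weight one, over a totally real field of degree $d\ge2$,
and prove that $\gg x/(\log x)^{3d+\varepsilon}$ of them have norm at most~$x$.
This is the largest possible order of magnitude up to a power of the logarithm.
The proof bounds from below the denominators of the antiderivative of the form with respect to one of its $d$ variables.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A prime $p$ is \emph{ordinary} for an elliptic newform $\sum a_nq^n$ if $a_p$ is a unit at some place above~$p$.
In weights $2$ and $3$ the Weil bound leaves so little room for $a_p$ to be divisible by $p$ that ordinary primes are plentiful; see \cite{Ge09},
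and \cite{Su20} for finer questions about Hilbert modular forms of parallel weight~$2$.
In higher weight this argument is not available, and even the infinitude of ordinary primes was recorded as open in \cite[\S1.1]{BCGNT25}.
Calegari, Dimitrov and Tang \cite[\S15.5]{CDT24} related the problem to denominators of Eichler integrals.
Very recently Wang, Yi and Zhang \cite{WYZ26} settled it for the discriminant $\sum\tau(n)q^n$:
they show that the common denominators of $\tau(n)/n$ grow exponentially, so that the ordinary primes have positive lower density.

Now let $F$ be a totally real field of degree $d\ge2$, with embeddings $\sigma_1,\dots,\sigma_d$ into $\overline\Q\subset\C$.
Let $\mathbf f$ be a cuspidal Hilbert newform over $F$, of any level and any character $\psi$ of finite order,
whose weights $k_1,\dots,k_d\ge1$ have the same parity. Put $k_0=\max k_i$ and normalise the Hecke eigenvalues $\lambda(\fa)$
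so that the Hecke polynomial at a good prime $\fp$ is
$$
X^2-\lambda(\fp)X+\psi(\fp)\Nm(\fp)^{k_0-1}.
$$
Suppose that $\fp$ has prime norm $p$ and divides neither the level nor the different.
For a valuation $v$ of $\overline\Q$ with $v(p)=1$, exactly one index $i$ makes $v\circ\sigma_i$ the $\fp$-adic valuation, and then
\begin{equation}
v(\lambda(\fp))\ge\frac{k_0-k_i}2.
\label{ord}
\end{equation}
We call $\fp$ \emph{$\sigma_i$-ordinary} if equality holds for some $v$ with this index~$i$.
This is the usual condition that the Newton and Hodge polygons at $\fp$ coincide; in parallel weight it says that $\lambda(\fp)$ is a $v$-adic unit.
Denote by $\pi_{\mathbf f}(x)$ the number of $\sigma_1$-ordinary primes of norm at most~$x$.

\begin{theorem}
\label{th1}
If $k_1\ge2$, then for every $\varepsilon>0$ and all large $x$,
$$
\pi_{\mathbf f}(x)\gg_{\mathbf f,\varepsilon}\frac{x}{(\log x)^{3d+\varepsilon}}.
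$$
\end{theorem}

The numbering of the embeddings is arbitrary, so only parallel weight one is excluded.
In particular, every other Hilbert newform has infinitely many ordinary primes, and $\log\pi_{\mathbf f}(x)\sim\log x$.
We do not obtain positive density, which the bound misses by the factor $(\log x)^{3d-1+\varepsilon}$.

Every elliptic newform of weight at least $2$ has a base change to every totally real field \cite[Theorem~1.2]{Di15},
and the base change satisfies $\lambda(\fp)=a_p$ at good primes of norm~$p$. Theorem~\ref{th1} therefore has the following consequence,
which does not follow from \cite{WYZ26} even for the discriminant.

\begin{corollary}
Let $F$ be a totally real Galois extension of $\Q$ of degree $d\ge2$. Every elliptic newform of weight at least $2$ has
$\gg x/(\log x)^{3d+\varepsilon}$ ordinary primes $p\le x$ that split completely in~$F$.
\end{corollary}

For example, for every $m$ there are $x^{1-o(1)}$ primes $p\le x$ with $p\equiv\pm1\bmod m$ and $p\nmid\tau(p)$.

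The overall scheme of the proof is the same as in \cite{WYZ26}. One forms a determinant from the Fourier coefficients of polynomials in antiderivatives,
and compares its size with its divisibility by an auxiliary prime~$\ell$. The divisibility comes from the fact that the antiderivatives
behave $\ell$-adically like quasimodular forms of bounded depth.
In $d$ variables there is a new obstacle. A determinant of order $T$ involves primes of norm about $T$ or more,
while approximation by forms of parallel weight supplies only about $T^{1/d}$ factors of $\ell$ per row.
We let \emph{only the first weight} grow quickly. The $\ell$-adic approximations then have poles along a single partial Hasse invariant,
and they lie in spaces whose dimension is linear in the order of the pole. This raises $T^{1/d}$ almost to~$T$.

\section{Preliminaries}
\label{sec:pre}

Let $\fo$ and $\fd$ be the ring of integers and the different of~$F$. We write $\nu_i=\sigma_i(\nu)$ for $\nu\in F$, and
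$$
q^\nu=\exp\bigl(2\pi i(\nu_1\tau_1+\dots+\nu_d\tau_d)\bigr), \qquad
\theta=\frac1{2\pi i}\,\frac{\partial}{\partial\tau_1}, \qquad \be=(1,0,\dots,0),
$$
where $\tau\in\HH^d$. Thus $\theta q^\nu=\nu_1q^\nu$. Modular forms are holomorphic, have weights in $\Z^d$ and live on congruence subgroups of $\SL_2(F)$.
Their exponents $\nu$ are totally positive or zero. For the group
$$
\Gamma_1(N)=\SL_2(F)\cap\begin{pmatrix}1+N\fo&\fd^{-1}\\ N\fd&1+N\fo\end{pmatrix}
$$
the exponents lie in~$\fo$. We use the following standard facts \cite{Fr90,Ra78,Sh78}.
All weights of a non-constant modular form are positive.
If the coefficients of a modular form lie in a number field, then they have bounded denominators,
and their Galois conjugates are the coefficients of a modular form of permuted weight;
in particular, the conjugates are bounded by a polynomial in the trace of~$\nu$. Galois conjugates of newforms are newforms.

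For a cusp form $f=\sum a(\nu)q^\nu$ with coefficients in a number field, let $\cD_f(x)$ be the least positive integer such that
$$
\cD_f(x)\,\frac{a(\nu)}{\nu_1}\quad\text{is an algebraic integer whenever}\quad \Nm\nu\le x.
$$

\begin{theorem}
\label{th2}
Let $f\ne0$ be a cusp form of weight $k$, with $k_1\ge2$, whose coefficients lie in a number field. Then for every $\varepsilon>0$ and all large $x$,
$$
\log\cD_f(x)\gg_{f,\varepsilon}\frac x{(\log x)^{3d-1+\varepsilon}}.
$$
\end{theorem}

The proof is completed in Section~\ref{sec:det}. Here we explain how these denominators detect ordinary primes.

Choose integral ideals $\ft_1=\fo,\ft_2,\dots$ representing the narrow ideal classes.
A newform $\mathbf f$ is a tuple of cusp forms $f_r$, one for each $\ft_r$. The form $f_r$ is modular on $\Gamma_1(N)$ if $N$ is divisible
by the product of $\ft_r$ and the level. Its coefficients are \cite[\S2]{Sh78}
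\begin{equation}
a_r(\nu)=\Nm(\ft_r)^{k_0/2}\,\lambda(\nu\ft_r^{-1})\prod_{i=1}^d\nu_i^{(k_i-k_0)/2}
\label{coef}
\end{equation}
for totally positive $\nu\in\ft_r$, and they lie in a number field.
For a valuation $v$ of $\overline\Q$ and an integral ideal $\fa\ne0$, put
$$
\beta_v(\fa)=v(\lambda(\fa))-\sum_{i=1}^d\frac{k_0-k_i}2\,v(\sigma_i\fa).
$$
This function is additive on coprime ideals, and \eqref{coef} gives
\begin{equation}
v(a_r(\nu))=\beta_v(\nu\ft_r^{-1})+\sum_{i=1}^d\frac{k_i}2\,v(\sigma_i\ft_r).
\label{beta}
\end{equation}
The next statement, which includes \eqref{ord}, is well known.

\begin{lemma}
\label{lem:int}
We have $\beta_v(\fa)\ge0$ for all $v$ and $\fa$. In particular, all $a_r(\nu)$ are algebraic integers.
\end{lemma}

\begin{proof}
Every $\fa$ has the form $\nu\ft_r^{-1}$, so $\beta_v$ is bounded below by \eqref{beta} and the boundedness of denominators.
Fix a prime $\fp$ and put $\mu=\frac12\sum_i(k_0-k_i)v(\sigma_i\fp)$. The Euler factor
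$$
\sum_{e\ge0}\lambda(\fp^e)X^e=\frac1{(1-\alpha X)(1-\alpha'X)}
$$
then converges for $v(X)>-\mu$. Hence $v(\alpha),v(\alpha')\ge\mu$ and $\beta_v(\fp^e)\ge0$.
\end{proof}

\begin{lemma}
\label{lem:imply}
Theorem~\textup{\ref{th2}} implies Theorem~\textup{\ref{th1}}.
\end{lemma}

\begin{proof}
Take $f=f_1$, which is non-zero because $a_1(1)=1$. Let $E$ be a Galois number field that contains the fields $\sigma_i(F)$ and all $\lambda(\fa)$.
Since $a_1(\nu)$ is integral and $\nu_1$ divides $\Nm\nu$, each prime $p$ contributes at most $\log x$ to $\log\cD_f(x)$.

Let $x$ be so large that all primes $p>\sqrt x$ are unramified in $E$ and coprime to the level.
Suppose that such a prime divides $\cD_f(x)$. Then $0\le v(a_1(\nu))<v(\nu_1)$ for some $v$ with $v(p)=1$ and some $\nu$ with $\Nm\nu\le x$.
The prime $\fp$ determined by $v\circ\sigma_1$ divides~$\nu$. As $p^2>x$, it has norm $p$ and divides $\nu$ exactly once. By Lemma~\ref{lem:int},
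$$
0\le\beta_v(\fp)\le\beta_v(\nu\fo)=v(a_1(\nu))<1.
$$
But $\beta_v(\fp)$ is an integer, so it vanishes and $\fp$ is $\sigma_1$-ordinary. Consequently
$$
\log\cD_f(x)\le\bigl(\sqrt x+\pi_{\mathbf f}(x)\bigr)\log x,
$$
and the claim follows.
\end{proof}

\section{The auxiliary functions}
\label{sec:aux}

From now on $f$ is as in Theorem~\ref{th2}. Multiplying $f$ and its argument by suitable positive integers does not affect what has to be proved.
We may therefore assume that the $a(\nu)$ are algebraic integers and that $f$ is modular on some $\Gamma_1(N)$.

Fix an integer $t\ge d+2$. Take $N\ge4$ sufficiently divisible; in particular, we require that all $\ft_r$ divide $N$
and that $f(\tau),f(2\tau),\dots,f(t\tau)$ are modular on $\Gamma_1(N)$.
Let $E$ be a Galois number field containing the fields $\sigma_i(F)$ and all $a(\nu)$.
Choose a prime $\ell>t$ which splits completely in $E$, does not divide $N$, and is coprime to some $\nu$ with $a(\nu)\ne0$.
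Fix an embedding $\iota\colon E\to\Q_\ell$, and let $\fl$ be the prime of $F$ determined by $\iota\circ\sigma_1$.
All implied constants below may depend on these choices, but not on the parameters $n$, $K$, $m$ and~$x$.

For $b=1,\dots,t$ put
$$
G_b=\sum_{\nu\notin\fl}\frac{a(\nu)}{\nu_1}\,q^{b\nu}, \qquad g_b=\theta G_b=b\sum_{\nu\notin\fl}a(\nu)q^{b\nu}.
$$
The function $g_b$ is a linear combination of translates of $f(b\tau)$ by elements of $\ell^{-1}\fd^{-1}$.
Hence it is a cusp form of weight $k$ on
$$
\Gamma=\Gamma_1(N\ell^2).
$$
The forms $g_1,\dots,g_t$ are non-zero, and they are linearly independent because the least norms of their exponents are distinct.
We write $G^\alpha=G_1^{\alpha_1}\dotsb G_t^{\alpha_t}$ and $|\alpha|=\alpha_1+\dots+\alpha_t$.
These monomials will be multiplied by forms of the unbalanced weight
$$
\kappa=(K,4,\dots,4).
$$

\begin{lemma}
\label{lem:mult}
For every large even $K$ there is a set $\mathcal B_K$ of $\asymp K$ linearly independent cusp forms of weight $\kappa$ on $\Gamma_1(N)$
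with the following properties. Their coefficients are algebraic integers. If $x\ge2$ and all $\nu_i\ll x^{1/d}$,
then all Galois conjugates of their coefficients at $q^\nu$ have absolute value at most $x^{O(K)}$.
\end{lemma}

\begin{proof}
The adelic cusp forms of level one and weight $\kappa$ have a basis of newforms.
By Shimizu's dimension formula their dimension is asymptotic to a positive constant times $\prod_i(\kappa_i-1)$
(see \cite{Sz63}, or \cite[Theorem~1.1]{We09}), so it is $\gg K$.
For some $r$ the components $f_r$ of these newforms therefore span a space of dimension $\gg K$, and we select $\mathcal B_K$ among them.

Integrality is Lemma~\ref{lem:int}. The trivial bound for Hecke eigenvalues gives $|\lambda(\fa)|\le\Nm(\fa)^K$, and the same holds for the conjugate newforms.
Furthermore, $\nu_i^{-1}\le\prod_{j\ne i}\nu_j\ll x$. The estimate now follows from~\eqref{coef}.
\end{proof}

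\section{Vanishing of polynomials in the antiderivatives}
\label{sec:zero}

We say that a $q$-series \emph{vanishes up to $x$} if its coefficient at $q^\nu$ is zero whenever $\Nm\nu\le x$, the case $\nu=0$ included.
Since $\Nm(\nu+\mu)\ge\Nm\nu$ for totally positive $\nu$ and $\mu$, such series form an ideal, which is stable under~$\theta$.
In this section we prove the following zero estimate.

\begin{theorem}
\label{th3}
There is a constant $C_0$ with the following property. Let $n$ be large and $n^t\le K\le\exp(n^t)$.
If $h_\alpha$ are modular forms of weight $\kappa$ on $\Gamma$, not all zero, then
$\sum_{|\alpha|=n}h_\alpha G^\alpha$ does not vanish up to $C_0Kn^{3dt+d-1}$.
\end{theorem}

What matters is that the bound is linear in~$K$. We begin with modular forms, for which we adapt Siegel's maximum argument.

\begin{lemma}
\label{lem:sturm}
Let $\max(1,\log A)\le B\le A$. Let $\phi\ne0$ be a modular form on $\Gamma$ of weight $w$, where $0\le w_1\le A$ and $0\le w_2,\dots,w_d\le B$.
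If $\phi$ vanishes up to $x$, then $x\ll AB^{d-1}$.
\end{lemma}

\begin{proof}
After multiplying by a power of a fixed form of parallel weight $4$, we may assume that $B\le w_1\ll A$ and $B\le w_i\ll B$ for $i\ge2$.
Choose finitely many $\gamma_j\in\SL_2(F)$ such that the points $\gamma_j\infty$ represent the cusps of $\SL_2(\fo)$.
Put $\Gamma^{(j)}=\SL_2(\fo)\cap\gamma_j\Gamma\gamma_j^{-1}$ and
$$
\Pi=\prod_j\ \prod_{\gamma\in\Gamma^{(j)}\backslash\SL_2(\fo)}\phi|\gamma_j^{-1}\gamma.
$$
This is a non-zero form on $\SL_2(\fo)$ whose weight $w'$ is a fixed multiple of~$w$.
Each $\Pi|\gamma_j$ has its exponents in a fixed fractional ideal $\fa$, and it vanishes up to $x$ because it contains the factor~$\phi$.

In particular, $\Pi$ is a cusp form. By reduction theory there is an index $j$ such that
$|(\Pi|\gamma_j)(\tau)|\prod_i(\operatorname{Im}\tau_i)^{w_i'/2}$ attains its maximum $M>0$ at a point whose imaginary part $y$ satisfies $y_1\dotsb y_d\gg1$.
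Integration at the heights $\operatorname{Im}\tau_i=w_i'/(4\pi\nu_i)$ bounds the coefficient of $q^\nu$ in $\Pi|\gamma_j$ by
$M\prod_i(4\pi e\nu_i/w_i')^{w_i'/2}$. Evaluating the series at the point of maximum, we obtain
\begin{equation}
1\le\sum_{\nu}\prod_{i=1}^d\bigl(u_ie^{1-u_i}\bigr)^{w_i'/2},
\qquad u_i=\frac{4\pi\nu_iy_i}{w_i'},
\label{max}
\end{equation}
where $\nu$ runs over totally positive elements of $\fa$ of norm greater than~$x$.
All of them have $\max_iu_i\ge U_0$, where $U_0^d\gg x/(AB^{d-1})$.

A box with sides parallel to the axes and of volume less than $\Nm\fa$ contains at most one point of~$\fa$.
For $U\ge6$, the number of $\nu$ with $U\le\max_iu_i<2U$ is therefore $O(U^dAB^{d-1})=O(U^de^{dB})$.
Each of them contributes at most $e^{-UB/4}$ to \eqref{max}, since $ue^{1-u}\le1$ for $u>0$ and $ue^{1-u}\le e^{-u/2}$ for $u\ge6$.
Summation over $U=U_0,2U_0,4U_0,\dots$ contradicts \eqref{max} unless $U_0\ll1$.
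\end{proof}

Let $\cQ$ be the algebra generated by all $\theta^j\phi$, where $\phi$ is modular on~$\Gamma$.
As usual for quasimodular forms, it is graded by weight, with $\theta$ adding $2\be$ to the weight.
It carries a derivation $\partial$ which lowers the weight by $2\be$, kills modular forms, and satisfies
\begin{equation}
(\partial\theta-\theta\partial)u=w_1u, \qquad
u|_w\gamma=\sum_{j\ge0}\frac{\partial^ju}{j!}\biggl(\frac{c_1}{2\pi i(c_1\tau_1+c_1')}\biggr)^j
\label{quasi}
\end{equation}
for $u$ of weight $w$ and $\gamma\in\Gamma$ with bottom row $(c,c')$.
These rules follow by differentiating the transformation law of a modular form;
the weight and $\partial u$ are well defined because $\Gamma$ is Zariski dense in $\SL_2^d$.
We say that $u$ has \emph{depth} at most $s$ if $\partial^{s+1}u=0$. Homogeneous elements of depth $0$ are modular.

The next lemma uses the Wronskian of the vector-valued form attached to a quasimodular form, a device known in one variable (see \cite{Pe20}).

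\begin{lemma}
\label{lem:wronski}
Let $A$, $B$ and $w$ be as in Lemma~\textup{\ref{lem:sturm}}. If $\Delta\in\cQ$ is non-zero, has weight $w$ and depth at most $s$, and vanishes up to $x$, then
$x\ll(s+1)^dAB^{d-1}$.
\end{lemma}

\begin{proof}
Consider the binary form
$$
\Psi(\tau;U,V)=\sum_{j=0}^s\frac{\partial^j\Delta(\tau)}{j!}\Bigl(\frac U{2\pi i}\Bigr)^j(U\tau_1+V)^{s-j}
=\sum_{j=0}^s\Psi_j(\tau)U^jV^{s-j},
$$
in which $\Psi_0=\Delta$. By \eqref{quasi}, its value at $(U,V)=(c_1,c_1')$ is $\Delta|_{w-s\be}\gamma$.
Such pairs are Zariski dense in $\C^2$, so
\begin{equation}
\Psi(\,\cdot\,;U,V)|_{w-s\be}\gamma=\Psi\bigl(\,\cdot\,;(U,V)\sigma_1(\gamma)\bigr)
\qquad\text{for}\quad\gamma\in\Gamma.
\label{vector}
\end{equation}
It follows that $W=\det(\theta^i\Psi_j)_{0\le i,j\le s}$ is a modular form of weight
$(s+1)(w-s\be)+s(s+1)\be=(s+1)w$.
Expansion along the column $j=0$ writes $W$ as a polynomial in $\tau_1$ whose coefficients are $q$-series vanishing up to~$x$.
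Being periodic, $W$ equals the constant term of this polynomial, so it vanishes up to~$x$.
In view of Lemma~\ref{lem:sturm}, it remains to show that $W\ne0$.

For $\tau'=(\tau_2,\dots,\tau_d)$, let $L(\tau')$ be the span of the binary forms $\Psi(\tau_1,\tau';U,V)$ as $\tau_1$ varies.
Fix a point $\tau'$ at which the dimension of this space is maximal. Then $L(\tau')\ne0$, and near $\tau'$ the map $L$ into a Grassmannian is continuous.
Take upper unipotent elements $\gamma\in\Gamma$ whose off-diagonal entries $\xi$ satisfy $\xi_2,\dots,\xi_d\to0$ and $|\xi_1|\to\infty$.
Then $\gamma\tau'\to\tau'$. By \eqref{vector}, the space $L(\tau')$ is the limit at infinity of its own orbit under the upper unipotent subgroup of $\SL_2(\C)$.
The limit at infinity of such an orbit in a projective variety is a fixed point, so $L(\tau')$ is stable under that subgroup.
The same argument applies to lower unipotent elements. Thus $L(\tau')$ is stable under $\SL_2(\C)$ and consists of all binary forms of degree~$s$.
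The functions $\Psi_j(\,\cdot\,,\tau')$ are therefore linearly independent, and $W\ne0$.
\end{proof}

Let $\cK$ be the graded ring obtained from $\cQ$ by inverting all non-zero homogeneous elements.
Both $\theta$ and $\partial$ extend to $\cK$, and the first rule in \eqref{quasi} remains valid.

We shall use the fact that \emph{if a quotient $y$ of two $q$-series is not constant, then neither is $\theta y$}.
Indeed, order the exponents by a generic positive linear form. After subtracting a constant, we may assume that the leading exponent $\mu$ of $y$ is non-zero.
Then $\mu_1\ne0$, so $\mu$ is also the leading exponent of~$\theta y$.

\begin{lemma}
\label{lem:exact}
A non-zero cusp form $g=\sum b(\nu)q^\nu$ of weight $k$ on $\Gamma$ is not equal to $\theta u$ for any $u\in\cK$ of weight $k-2\be$.
\end{lemma}

\begin{proof}
Suppose that $g=\theta u$. From $\partial^jg=0$ and \eqref{quasi} we get
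$$
\theta\partial^ju=-j(k_1-1-j)\,\partial^{j-1}u \qquad\text{for}\quad j\ge1.
$$
Hence $y=\partial^{k_1-2}u$ satisfies $\theta\partial y=0$ and $\theta^{k_1-1}y=Cg$ with $C\ne0$.

The first equation makes $\partial y$ a constant. Its second weight is $k_2>0$, so $\partial y=0$.
Write $y=P/Q$ with homogeneous $P,Q\in\cQ$, and take $j$ maximal with $\partial^jQ\ne0$.
Then $\partial^jP=y\,\partial^jQ$ exhibits $y$ as a quotient of modular forms.
The second equation shows that $y$ differs by a constant from $C\sum b(\nu)\nu_1^{1-k_1}q^\nu$, which converges on $\HH^d$.
So $y$ is a non-constant holomorphic modular form whose first weight is $2-k_1\le0$. This is impossible.
\end{proof}

The remaining step combines the classical arguments of Ostrowski and Shidlovsky.

\begin{proof}[Proof of Theorem~\textup{\ref{th3}}]
Give the indeterminates $X_1,\dots,X_t$ the weight $k-2\be$, and extend $\theta$ to $\cK[X_1,\dots,X_t]$ by $\theta X_b=g_b$.
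Put $P=\sum h_\alpha X^\alpha$ and let $\mathcal M$ be the $\cK$-span of $P,\theta P,\theta^2P,\dots$\,.
This is a $\theta$-stable graded module of polynomials of degree at most~$n$.
It has a basis $P,\theta P,\dots,\theta^{\rho-1}P$, where $\rho\le\binom{n+t}t\ll n^t$.

We claim that $1\in\mathcal M$. Order the monomials by degree and then lexicographically.
Among the non-zero elements of $\mathcal M$ that are homogeneous in weight, choose $P_0=\sum u_\beta X^\beta$ with the least leading monomial $X^\alpha$,
and normalise it by $u_\alpha=1$. Minimality forces $\theta P_0=0$.
In particular, the $u_\beta$ with $|\beta|=|\alpha|$ are constants.
If $\alpha\ne0$, take a divisor $X^\beta$ of $X^\alpha$ of degree $|\alpha|-1$.
The coefficient of $X^\beta$ in $\theta P_0$ is the sum of $\theta u_\beta$ and a non-trivial $\C$-linear combination of $g_1,\dots,g_t$.
Its vanishing contradicts Lemma~\ref{lem:exact}. Hence $P_0=1$.

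The coefficient of $X^\beta$ in $\theta^jP$ lies in $\cQ$, has depth at most $j$, and has weight
$$
\kappa+(n-|\beta|)(k-2\be)+2j\be.
$$
Let $\Delta$ be a non-zero minor of order $\rho$ of the coefficient matrix of our basis.
Its weights are non-negative, the first is $O(n^tK)$ and the others are $O(n^{t+1})$, and its depth is $O(n^{2t})$.
Since $1\in\mathcal M$, Cramer's rule gives $\Delta=\sum_{j<\rho}A_j\,\theta^jP$ with $A_j\in\cQ$.

Now substitute $X_b=G_b$, an operation which commutes with~$\theta$.
If $\sum h_\alpha G^\alpha$ vanishes up to $x$, then so does $\Delta$, and Lemma~\ref{lem:wronski} yields
\[
x\ll n^{2td}\cdot n^tK\cdot n^{(t+1)(d-1)}=Kn^{3dt+d-1}. \qedhere
\]
\end{proof}

\section{\texorpdfstring{$\ell$-adic}{l-adic} properties of the antiderivatives}
\label{sec:adic}

In this section we regard $E$ as a subfield of $\Q_\ell$ by means of~$\iota$, so that the $G_b$ have coefficients in~$\Z_\ell$.
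In one variable, Eichler integrals deprived of the exponents divisible by $\ell$ are overconvergent by Coleman's theory \cite{Co96}.
Below we obtain a version of this in one direction by interpolating powers of the Gauss--Manin connection, in the spirit of \cite{AI21}.
Overconvergence in only some of the directions is studied, for instance, in \cite{DH24}.
No results of these three papers are needed, only the following basic facts, for which we refer to \cite{Ra78}, \cite[Chapters I, II]{Ka78}, \cite{AG05} and \cite{Dm04}.

\begin{itemize}
\item[(a)] Principally polarised Hilbert--Blumenthal abelian schemes with a $\mu_N$-level structure are parametrised by a smooth $\Z_\ell$-scheme $\cX$,
a model of $\Gamma_1(N)\backslash\HH^d$, whose special fibre $\overline\cX$ is irreducible of dimension~$d$.
The Hodge bundle is the sum of line bundles $\omega_i$ indexed by the embeddings $\iota\circ\sigma_i$; write $\omega^w=\bigotimes_i\omega_i^{w_i}$.
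These bundles extend to a projective toroidal compactification. By Koecher's principle, so do all global sections of $\omega^w$ on $\cX$ and on~$\overline\cX$.

\item[(b)] The Tate object is defined over a ring of $q$-series with coefficients in $\Z_\ell$.
Let $\Lambda$ be the completed localisation of this ring at~$(\ell)$, a discrete valuation ring with uniformiser~$\ell$.
The $q$-expansion principle says that the closed point of $\operatorname{Spec}\Lambda$ maps to the generic point of~$\overline\cX$.
It also says that a form of weight $w$ on $\Gamma_1(N)$ with coefficients in the ring of integers of $E$ is a section of $\omega^w$ on~$\cX$.
If the coefficients are arbitrary algebraic integers, any extension of $\iota$ makes the form an element of $H^0(\cX,\omega^w)\otimes\overline\Z_\ell$.

\item[(c)] The first component $\cH$ of relative de Rham cohomology has rank $2$ and contains $\omega_1$, with $\cH/\omega_1\simeq\omega_1^{-1}$.
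The Kodaira--Spencer map identifies $\Omega^1_{\cX/\Z_\ell}$ with $\bigoplus_i\omega_i^2$.
On the Tate object the $\omega_i$ have canonical bases $\omega_{i,\mathrm{can}}$.
The Gauss--Manin derivative $\nabla_\theta$ kills $\omega_{i,\mathrm{can}}$ for $i\ge2$.
The element $\eta=\nabla_\theta\,\omega_{1,\mathrm{can}}$ completes $\omega_{1,\mathrm{can}}$ to a basis of $\cH$, and $\nabla_\theta\eta=0$.

\item[(d)] As $\ell$ splits completely, Verschiebung induces a surjection $\cH\to\omega_1^\ell$ on~$\overline\cX$.
Its restriction to $\omega_1$ is the partial Hasse invariant, a section of $\omega_1^{\ell-1}$ with $q$-expansion~$1$.
The zero scheme $Z$ of this section does not meet the boundary, so it is projective.
\end{itemize}

\begin{lemma}
\label{lem:dim}
If $w_1\ge0$, $B\ge1$ and $|w_2|,\dots,|w_d|\le B$, then
$$
\dim H^0(\overline\cX,\omega^w)\ll(w_1+B)B^{d-1}.
$$
\end{lemma}

\begin{proof}
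On a projective scheme of dimension $e$, a product of fixed line bundles with exponents $O(B)$ has $O(B^e)$ independent sections.
By (a), this settles the case $w_1<\ell-1$.
On $Z$ the surjection in (d) gives $\omega_1^{-1}\simeq\omega_1^\ell$.
Thus $\omega^w|_Z$ depends on $w_1$ only modulo $\ell+1$, and $\dim H^0(Z,\omega^w)\ll B^{d-1}$ uniformly in~$w_1$.
Now apply repeatedly the exact sequence $0\to\omega^{w-(\ell-1)\be}\to\omega^w\to\omega^w|_Z\to0$.
\end{proof}

Put $\cN_{w,s}=\omega^{w-s\be}\otimes\operatorname{Sym}^s\cH$. Then $\cN_{w,s-1}$ is a subbundle of $\cN_{w,s}$ with quotient $\omega^{w-2s\be}$,
and the unions $\cN_w=\bigcup_s\cN_{w,s}$ form a graded algebra.
With $Y=\eta/\omega_{1,\mathrm{can}}$, local sections of $\cN_{w,s}$ have expansions in $\Lambda[Y]$ of degree at most~$s$.
For a point $z\in\overline\cX$ we identify the stalk $(\cN_w)_z$ on $\cX$ with its image in $\Lambda[Y]$. By (b) this is legitimate, and moreover
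\begin{equation}
(\cN_w)_z\cap\ell^m\Lambda[Y]=\ell^m(\cN_w)_z \qquad\text{for}\quad m\ge0.
\label{sat}
\end{equation}

The Gauss--Manin connection, followed by the projection of $\Omega^1$ to $\omega_1^2$, defines by Leibniz's rule a derivation
$\nabla\colon\cN_w\to\cN_{w+2\be}$. According to (c), it sends $uY^i$ to $(\theta u)Y^i+(w_1-i)uY^{i+1}$.
For $\phi\in H^0(\cX,\omega^k)$ and $J\ge0$, induction gives
\begin{equation}
\nabla^J\phi=\sum_{i=0}^JP_i(J)\,\theta^{J-i}\phi\cdot Y^i,
\qquad P_i(J)=\binom Ji\prod_{e=1}^i(k_1+J-e).
\label{nabla}
\end{equation}
The polynomial $P_i$ has degree $2i$, and its values at integers are divisible by~$i!$.
Crucially, $P_i(-1)=0$ for $i>k_1-2$.

For each $z\in\overline\cX$ fix a lift $H_z\in1+\ell\Lambda$ of the partial Hasse invariant to the stalk of $\omega_1^{\ell-1}$. The modules
$$
\cP_z(w,e)=H_z^{-e}(\cN_{w+e(\ell-1)\be})_z\subset\Lambda[Y]
$$
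increase with $e\ge0$ and satisfy the analogue of~\eqref{sat}.
We say that $\Phi\in\Lambda[Y]$ has \emph{weight $w$ and class $n$} if for every $z$ it is an $\ell$-adically convergent sum
\begin{equation}
\Phi=\sum_{j\ge0}\ell^j\Phi_j \qquad\text{with}\quad \Phi_j\in\cP_z\bigl(w,8\ell(j+n)\bigr).
\label{class}
\end{equation}
Weights and classes add under multiplication, and sections of $\omega^w$ on $\cX$ have class~$0$.

\begin{lemma}
\label{lem:over}
Let $\phi=\sum b(\nu)q^\nu\in H^0(\cX,\omega^k)$ be a cusp form. Then
$$
\Phi=\sum_{i=0}^{k_1-2}P_i(-1)Y^i\sum_{\nu\notin\fl}b(\nu)\nu_1^{-1-i}q^\nu
$$
has weight $k-2\be$ and class $1$.
\end{lemma}

\begin{proof}
Fix $z$. For $j\ge1$ put $J=(\ell-1)j-1$ and
$$
u_j=H_z^{-2j}\nabla^J\phi\in\cP_z(k-2\be,2j).
$$
Using \eqref{nabla}, write $u_j=u_j'+u_j''$, where the two parts collect the exponents $\nu\notin\fl$ and $\nu\in\fl$ of $\phi$, respectively.
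The formula for $u_j'$ also makes sense at $j=0$, where it gives $u_0'=\Phi$.

The coefficient of $Y^i$ in $u_j''$ is divisible by $i!\,\ell^{J-i}$ for $i\le J$, and it is zero otherwise. Since $J\ge j$,
\begin{equation}
u_j''\equiv0\pmod{\ell^{\lfloor j/\ell\rfloor}}.
\label{c1}
\end{equation}
Let $S$ denote the shift $j\mapsto j+1$. The coefficient of $Y^i$ in $u_j'$ is the product of the three sequences
$$
P_i\bigl((\ell-1)j-1\bigr), \qquad H_z^{-2j}, \qquad \sum_{\nu\notin\fl}b(\nu)\nu_1^{-1-i}\bigl(\nu_1^{\ell-1}\bigr)^jq^\nu.
$$
The $e$th differences of the last two are divisible by $\ell^e$, because $H_z\equiv\nu_1^{\ell-1}\equiv1\bmod\ell$.
All differences of the first are divisible by $i!$, and those of order greater than $2i$ vanish.
By Leibniz's rule for differences, the $e$th difference of the product is divisible by $i!\,\ell^{\max(e-2i,0)}$. Therefore
\begin{equation}
\bigl((S-1)^eu'\bigr)_j\equiv0\pmod{\ell^{\lfloor e/(2\ell)\rfloor}} \qquad\text{for}\quad j\ge0.
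\label{c2}
\end{equation}

For $e\ge1$ the polynomial
$$
Q_e(S)=S^e\sum_{i=0}^{e-1}\binom{e+i-1}i(1-S)^i
$$
has degree less than $2e$, is divisible by $S^e$, and is congruent to $1$ modulo $(S-1)^e$ in $\Z[S]$.
Hence $(Q_e(S)u)_0$ lies in $\cP_z(k-2\be,4e)$, and by \eqref{c1} and \eqref{c2} it is congruent to $\Phi$ modulo $\ell^{\lfloor e/(2\ell)\rfloor}$.
Taking $e=2\ell(j+1)$, we find $\Phi^{(j)}\in\cP_z(k-2\be,8\ell(j+1))$ with $\Phi^{(j)}\equiv\Phi\bmod\ell^{j+1}$.
By \eqref{sat}, the difference $\Phi^{(j)}-\Phi^{(j-1)}$ lies in $\ell^j\cP_z(k-2\be,8\ell(j+1))$. This gives \eqref{class} with $n=1$.
\end{proof}

Applying the lemma to $\phi=bf(b\tau)$, we obtain polynomials $\widehat G_b\in\Lambda[Y]$ of weight $k-2\be$, class $1$ and degree at most $k_1-2$,
whose values at $Y=0$ are the~$G_b$.

\begin{theorem}
\label{th4}
Let $n\ge1$, $K\ge k_1n$ and $m\ge0$. The reductions modulo $\ell^{m+1}$ of the series $hG^\alpha$, where $h\in H^0(\cX,\omega^\kappa)$ and $|\alpha|=n$,
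span a $\Z_\ell$-module that can be generated by $O(n^d(K+m))$ elements.
\end{theorem}

\begin{proof}
Let $\cW$ be the $\Z_\ell$-span of the products $h\widehat G^\alpha$. It is finitely generated by~(a).
Its elements have weight $w=\kappa+n(k-2\be)$, class $n$, and degree at most $s=n(k_1-2)$ in~$Y$.
It suffices to bound the number of generators of $\cW/(\cW\cap\ell^{m+1}\Lambda[Y])$, since we may then put $Y=0$.

The saturation $(\cW\otimes\Q_\ell)\cap\Lambda[Y]$ is a lattice. It has a basis $\Phi_1,\Phi_2,\dots$ such that suitable multiples $\ell^{e_i}\Phi_i$ form a basis of~$\cW$.
The $\Phi_i$ remain linearly independent over $\mathbb F_\ell$ modulo $\ell\Lambda[Y]$. We have to count the indices with $e_i\le m$.

For such an index, $\ell^m\Phi_i\in\cW$. Put $e=8\ell(m+n)$ and $w'=w+e(\ell-1)\be$.
By \eqref{class}, for every $z$ the element $H_z^e\ell^m\Phi_i$ is congruent modulo $\ell^{m+1}$ to an element of $(\cN_{w'})_z$.
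By \eqref{sat}, the latter is divisible by $\ell^m$ in that stalk.
Since $H_z\equiv1\bmod\ell$, the reduction of $\Phi_i$ modulo $\ell$ is the expansion of a rational section of $\cN_{w'}$ on $\overline\cX$ which is regular at~$z$.
This section is determined by its expansion, so it does not depend on $z$ and is regular everywhere.
It lies in the subbundle $\cN_{w',s}$, because its degree in $Y$ is at most~$s$.

The number of indices is thus at most
$$
\dim H^0(\overline\cX,\cN_{w',s})\le\sum_{j=0}^s\dim H^0(\overline\cX,\omega^{w'-2j\be})\ll n\cdot(K+m)n^{d-1}
$$
by Lemma~\ref{lem:dim}.
\end{proof}

\section{The determinant}
\label{sec:det}

\begin{proof}[Proof of Theorem~\textup{\ref{th2}}]
Let $n$ be large, let $K$ be even, and assume that
\begin{equation}
n^t\le K\le\exp(n^t), \qquad x\ge C_0Kn^{3dt+d-1}.
\label{range}
\end{equation}
Consider the series $hG^\alpha$ with $h\in\mathcal B_K$ and $|\alpha|=n$. Their number is
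$$
T\asymp Kn^{t-1}.
$$
By Theorem~\ref{th3}, no non-trivial linear combination of them vanishes up to~$x$.
So there are $T$ exponents $\nu$ of norm at most $x$ at which the coefficients of these series form a matrix with determinant $\delta\ne0$.
We index the rows by the exponents.

If $\epsilon\equiv1\bmod N\ell^2$ is a unit, replacing $\nu$ with $\epsilon^2\nu$ multiplies the corresponding row by
$\prod_i\epsilon_i^{w_i}$, where $w=\kappa+n(k-2\be)$. By Dirichlet's unit theorem we may therefore assume that all our exponents satisfy $\nu_i\ll x^{1/d}$.
Each entry is then a sum of at most $x^{O(n)}$ products of one coefficient of $h$ and $n$ numbers $a(\mu)/\mu_1$.
The exponents $\mu$ involved satisfy $\mu_i\le\nu_i$ for all $i$, hence $\Nm\mu\le x$ and $\mu_i^{-1}\ll x$. It follows that
$$
\delta'=\cD_f(x)^{nT}\delta
$$
is a non-zero algebraic integer. By Lemma~\ref{lem:mult} and the inequalities $n\le K$ and $T\ll x$, all its conjugates have absolute value at most
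\begin{equation}
\cD_f(x)^{nT}x^{O(KT)}.
\label{upper}
\end{equation}

Next take $m=\lfloor cKn^{t-1-d}\rfloor$, where $c>0$ is a small constant.
Since $t\ge d+2$ and $n$ is large, the number of generators in Theorem~\ref{th4} is at most $T/2$.
Embed $\overline\Q$ in $\overline\Q_\ell$ by any extension of~$\iota$.
By (b) and Theorem~\ref{th4}, all columns of our matrix are congruent modulo $\ell^{m+1}$ to $\overline\Z_\ell$-linear combinations
of at most $T/2$ fixed integral columns. Expanding the determinant by multilinearity, we see that the $\ell$-adic valuation of $\delta$,
and hence of $\delta'$, is at least $(m+1)T/2$.

Let $E'\supset E$ be a number field that contains~$\delta'$. Exactly $[E':E]$ of its embeddings in $\overline\Q_\ell$ extend~$\iota$.
The norm of $\delta'$ from $E'$ to $\Q$ is therefore a non-zero integer of $\ell$-adic valuation at least $[E':E](m+1)T/2$.
Compare this with \eqref{upper}, take logarithms and divide by $[E':E]\,T$. The result is
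\begin{equation}
Kn^{t-1-d}\le C_1\bigl(K\log x+n\log\cD_f(x)\bigr)
\label{main}
\end{equation}
with a constant $C_1\ge1$ independent of $n$, $K$ and~$x$.

Given a large $x$, we now choose
$$
n=\bigl\lceil(2C_1\log x)^{1/(t-1-d)}\bigr\rceil
$$
and let $K$ be the largest even integer with $C_0Kn^{3dt+d-1}\le x$.
Then \eqref{range} holds, and the term $C_1K\log x$ is at most half of the left-hand side of~\eqref{main}. Therefore
$$
\log\cD_f(x)\gg Kn^{t-2-d}\gg\frac x{n^{(3d-1)t+2d+1}}\gg\frac x{(\log x)^{e(t)}},
$$
where
$$
e(t)=\frac{(3d-1)t+2d+1}{t-1-d}.
$$
Since $e(t)\to3d-1$ as $t\to\infty$, it remains to fix $t$ sufficiently large in terms of~$\varepsilon$.
\end{proof}

By Lemma~\ref{lem:imply}, this also completes the proof of Theorem~\ref{th1}.

\section{Final remarks}
\label{sec:FR}

The loss of a power of $\log x$ has a single origin, the term $K\log x$ in \eqref{main}, which comes from the size of the forms in Lemma~\ref{lem:mult}.
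It forces the degree $n$ to grow with~$x$; the exponent $3d$ then records the dependence of Theorem~\ref{th3} on~$n$.
If that term could be replaced by $O(K\log n)$, a fixed $n$ would give positive lower density.
In one variable this is achieved with powers of a modular function, as in \cite{WYZ26}.
The forms of weights $(K,4,\dots,4)$ are not closed under multiplication, and we do not know how to construct equally small ones among them.

The primes in Theorem~\ref{th1} have degree one, and each is ordinary for at least one valuation of the coefficient field.
The argument does not give ordinarity at all primes above $p$, or for all valuations above $p$, at the same time.

Finally, the form $f$ in Theorem~\ref{th2} need not be an eigenform, and its weights need not have the same parity.
The estimate there is optimal up to the logarithmic factor, because $\cD_f(x)$ divides a fixed multiple of
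$\operatorname{lcm}(1,2,\dots,\lfloor Cx\rfloor)$ for some constant~$C$, so that $\log\cD_f(x)\ll x$.

\end{document}
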